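\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ga}{\overline G}
\newcommand{\Gs}{\widetilde G}
\newcommand{\OO}{\mathcal O}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\wt}{\widetilde}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}

\begin{document}

\title[Poisson models of character varieties]{Birational Poisson models of character varieties\\ via the tautological torsor}
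\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any complex simple algebraic group and $\Sigma$ a compact oriented surface of genus at least three. We prove that the identity component of the $G$-character variety of $\Sigma$, with its Goldman bracket, is not Poisson birational to a smooth proper Poisson variety. Nor is it Poisson birational to an affine space with a polynomial bracket. In particular, it has no rational log-canonical coordinates and no rational Darboux coordinates. This settles the Poisson Gelfand--Kirillov problem for these varieties in all Lie types.

The obstruction is the torsor of frames of the generic local system. We show that it extends across every divisor, on every birational model, along which the bracket has no pole. The proof reduces the torsor to the normalizer of a torus along a curve, and uses the commutativity of functions supported on disjoint subsurfaces.
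\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context}
The variety $X$ of characters of a surface group in a complex simple group $G$ carries the Poisson bracket of Goldman \cite{Go84,Go86}. Much of the work on its geometry and quantization rests on \emph{log-canonical} coordinates, i.e.\ coordinates satisfying $\{z_i,z_j\}=c_{ij}z_iz_j$ with $c_{ij}\in\C$. For punctured surfaces, these are provided by Fock--Goncharov \cite{FG} and Goncharov--Shen \cite{GS}. They live on a finite cover of $X$, obtained by choosing invariant flags at the punctures.

Closed surfaces are harder. Fenchel--Nielsen coordinates and the more recent systems of Bertola--Korotkin--Pillet \cite{BKP} involve eigenvalues of holonomies, and so are multivalued on $X$. Chekhov and Shapiro \cite{CS} construct cluster coordinates on the Teichm\"uller space of genus two, and carry out part of the construction in higher genus. On the quantum side, the skein algebra of a closed surface embeds in a localized quantum torus \cite{DS} and degenerates to a subalgebra of a quantum torus \cite{BKL}.

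This leaves the question of whether the field $\C(X)$ itself is generated by log-canonical coordinates. It is an instance of the Poisson Gelfand--Kirillov problem of Goodearl--Launois \cite{GL}. A weaker question asks whether the Goldman bracket is regular on some smooth projective model of $X$. It may be compared with the existence of log Calabi--Yau compactifications of relative character varieties \cite{Wh,Su}, which are allowed to be singular. We answer both questions negatively.

\subsection{Guiding principle}
A general point of $X$ determines a representation only up to conjugacy. The representations with the generic character form a torsor $E$ over $\C(X)$ under the adjoint group $\Ga$. We call it the \emph{tautological torsor}. It is ramified along some divisors on birational models of $X$, and our principle is that the Goldman bracket has a pole along each of these divisors.

\subsection{Extension of the tautological torsor}
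Throughout the paper, $G$ is a connected complex algebraic group with simple Lie algebra, and $\Sigma$ is a compact connected oriented surface of genus at least three, with or without boundary. We write $X$ for the component of $\Hom(\pi_1\Sigma,G)/\!\!/G$ containing the trivial character, and set $F\coloneqq\C(X)$. There is no other component if $G$ is simply connected or $\Sigma$ has boundary.

\begin{mtheorem}\label{main1}
Let $v$ be a discrete valuation of $F$, trivial on $\C$, whose valuation ring is closed under the Goldman bracket. Then $E$ extends to a $\Ga$-torsor over the completion of this ring.
\end{mtheorem}

No assumption is made on the centre of $v$, which may lie in the singular locus of $X$ or at infinity.

\subsection{Non-existence of Poisson models}
Two irreducible Poisson varieties are \emph{Poisson birational} if their function fields are isomorphic as Poisson $\C$-algebras.

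\begin{mtheorem}\label{main2}
The variety $X$ is not Poisson birational to a smooth proper Poisson variety, nor to an affine space with a polynomial Poisson bracket. The same holds for $X\times X'$, where $X'$ is any irreducible Poisson variety.
\end{mtheorem}

\begin{corollary}\label{cor}
There are no algebraically independent generators $z_1,\dots,z_n$ of $F$ for which all the brackets $\{z_i,z_j\}$ lie in $\C[z_1,\dots,z_n]$. In particular, $X$ has no rational log-canonical coordinates and no rational Darboux coordinates.
\end{corollary}

We make no claim about genus two, or about the other components of the character variety.

Galois-cohomological obstructions to the Gelfand--Kirillov conjecture for Lie algebras go back to Alev--Ooms--Van den Bergh \cite{AOV}, and to Premet \cite{Pr} and Colliot-Th\'el\`ene--Kunyavski\u{\i}--Popov--Reichstein \cite{CKPR}. Valuations compatible with a bracket are used to distinguish Poisson fields by Huang--Tang--Wang--Zhang \cite{HTWZ}. Our last step is a standard use of unramified cohomology \cite{CT}, applied only to those valuations along which the bracket is regular.

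\subsection{Organization}
Section \ref{s:char} introduces the tautological torsor and three subsurfaces of $\Sigma$. Section \ref{s:val} concerns valuations on Poisson fields. In Section \ref{s:pants}, we study a chart for framed local systems on a pair of pants. Main Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{s:ext} and \ref{s:non}, respectively.

\section{Character varieties and the tautological torsor}\label{s:char}

This section fixes notation and shows that every $\Ga$-torsor is a specialization of $E$. We then attach Poisson subfields of $F$ to subsurfaces.

\subsection{Notation and conventions}
Let $\g$ be the Lie algebra of $G$, with Killing form $\langle\cdot,\cdot\rangle$, and let $\Gs$ be the simply connected cover of $G$. Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$ of $\Ga$. Let $W$ be the Weyl group and $\alpha_1,\dots,\alpha_r$ the simple roots, with reflections $s_1,\dots,s_r$. The simple roots form a basis of the character lattice of $T$. Choose root homomorphisms $\mathrm{SL}_2\to\Ga$, and let $e_i(t)$, $f_i(t)$, $n_i(t)$ be the images of
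\[
\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
\begin{pmatrix}0&t\\-t^{-1}&0\end{pmatrix}.
\]
Let $\psi_i:U\to\mathbb G_a$ be the homomorphism with $\psi_i(e_j(t))=\delta_{ij}t$. We identify Borel subgroups with points of $\Ga/B^-$. An element of $T$ is \defn{strongly regular} if its centralizer is $T$.

\subsection{The tautological torsor}
Put $\pi=\pi_1\Sigma$. The variety $\Hom(\pi,\Gs)$ is irreducible; see \cite{Li} for closed $\Sigma$. Its image $R\subseteq\Hom(\pi,G)$ is the component of the trivial representation, and $X=R/\!\!/\Ga$.

Call a representation \defn{good} if its image in $\Ga$ lies in no proper parabolic subgroup and has trivial centralizer. The good representations form a smooth dense open subset $R^\circ\subseteq R$. It is a principal $\Ga$-bundle over a smooth open subset $X^\circ\subseteq X$; see \cite{Go84,JM}. The same statements hold for $\Hom(\pi',\Ga)$ when $\pi'$ is free of rank at least two.

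\begin{definition}
The \defn{tautological torsor} $E$ is the generic fibre of $R^\circ\to X^\circ$.
\end{definition}

\begin{lemma}\label{l:versal}
Every $\Ga$-torsor $E'$ over a field $K\supseteq\C$ is the fibre of $R^\circ\to X^\circ$ over some point of $X^\circ(K)$.
\end{lemma}

\begin{proof}
Let $G'$ be the twist of $\Gs$ by $E'$. It is a connected reductive $K$-group, so $G'(K)$ is Zariski dense. Choose a surjection from $\pi$ onto the free group of rank two. It gives an equivariant map $\Gs^2\to R$, and the preimage of $R^\circ$ is open and non-empty. The twist of $R^\circ$ by $E'$ therefore has a $K$-point. Such a point is an equivariant morphism $E'\to R^\circ$, which identifies $E'$ with a fibre.
\end{proof}

\subsection{Subsurfaces}\label{ss:sub}
At a good representation $\rho$, the Killing form identifies the cotangent space of $X$ with $H_1(\Sigma,\g_\rho)$. The Goldman bivector is the intersection pairing on this space.

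Choose disjoint subsurfaces $H,S\subseteq\Sigma$ of genus one and two, respectively, each with one boundary circle. View $S$ as the double of a pair of pants $P$, with a disc removed from the second copy. The boundary curves $c_1,c_2,c_3$ of $P$ then cut $S$ into $P$ and a four-holed sphere $Q$. Folding gives a retraction of $S$ onto $P$, whose restriction to $Q$ is surjective on fundamental groups.

For $\Sigma'\in\{H,S,P\}$, set
\[
F_{\Sigma'}\coloneqq\C\big(\Hom(\pi_1\Sigma',\Ga)\big)^{\Ga}.
\]
Every element of $\Gs$ is a commutator \cite{Ree}. Hence the restriction map $R\to\Hom(\pi_1\Sigma',\Ga)$ is surjective for $\Sigma'=H$ and $\Sigma'=S$. By the retraction, it is also surjective for $\Sigma'=P$. We obtain inclusions $F_H\subseteq F$ and $F_P\subseteq F_S\subseteq F$.

The differential of a function in $F_{\Sigma'}$ is represented by a cycle in $\Sigma'$. These inclusions are therefore Poisson, and
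\begin{equation}\label{e:commute}
\{F_H,F_S\}=0.
\end{equation}
Since restriction is equivariant, $E$ is the base change of the tautological torsor $E_{\Sigma'}$ over $F_{\Sigma'}$, for each of the three subsurfaces.

\section{Valuations on Poisson fields}\label{s:val}

We compare two ways in which a valuation can be compatible with a bracket. All fields contain $\C$. All valuations are trivial on $\C$, and are either discrete of rank one or trivial. Recall that derivations and Poisson brackets extend uniquely to finite field extensions.

\subsection{Regular and logarithmic valuations}
For a non-zero element $f$ of a Poisson field, put $\delta_f\coloneqq f^{-1}\{f,\cdot\}$. Note that $\delta_{fg}=\delta_f+\delta_g$.

\begin{definition}
A derivation $\delta$ is \defn{$v$-bounded} if $v(\delta f)\ge v(f)$ for all $f$. A valuation $v$ on a Poisson field is \defn{regular} if its ring $\OO_v$ is closed under the bracket. It is \defn{logarithmic} if every $\delta_f$ is $v$-bounded, i.e.\ if $v(\{f,g\})\ge v(f)+v(g)$ for all $f,g$.
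\end{definition}

\begin{lemma}\label{l:dich}
Let $v$ be a regular valuation on a Poisson field $L$, and $L'\subseteq L$ a Poisson subfield. Suppose that $h\in L^\times$ satisfies $v(h)\ne0$ and $\{h,L'\}=0$. Then $v|_{L'}$ is logarithmic.
\end{lemma}

\begin{proof}
Write $h=\varpi^mu$, where $\varpi$ is a uniformizer, $u$ is a unit and $m\neq0$. Let $f\in L'$ be a unit. Then $\delta_f(\OO_v)\subseteq\OO_v$, and
\[
0=\frac{\delta_fh}{h}=m\,\frac{\delta_f\varpi}{\varpi}+\frac{\delta_fu}{u}.
\]
It follows that $\delta_f\varpi\in\varpi\OO_v$, so $\delta_f$ is $v$-bounded.

Now take any non-zero $f,g\in L'$. If $v(g)=0$, the required inequality holds because $\delta_g$ is bounded. Otherwise, $f'=f^{v(g)}g^{-v(f)}$ is a unit in $L'$, and $\delta_{f'}g=v(g)\,\delta_fg$. The inequality follows from the boundedness of $\delta_{f'}$.
\end{proof}

\begin{lemma}\label{l:finite}
Let $\wt L/L$ be a finite extension of Poisson fields, and $v$ a valuation on $\wt L$. If $v|_L$ is logarithmic, then so is $v$.
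\end{lemma}

\begin{proof}
We may assume that $v$ is non-trivial. We first show that a bounded derivation $\delta:L\to\wt L$ has a bounded extension to $\wt L$. Since $\delta$ is continuous, we may pass to completions for this purpose.

The maximal unramified subextension has valuation ring $\OO_L[\theta]$, where $\theta$ is a root of a monic polynomial $\phi$ and $\phi'(\theta)$ is a unit. Differentiating $\phi(\theta)=0$ shows that $\delta\theta$ is integral. A uniformizer of $L$ remains a uniformizer, so $\delta$ is bounded on this subextension. The residue characteristic is zero, so the valuation ring of $\wt L$ is obtained by further adjoining a root $\varpi^{1/e}$ of a uniformizer. Its logarithmic derivative $\delta\varpi/(e\varpi)$ is integral. This proves the assertion.

Consequently, $\delta_f$ is bounded on $\wt L$ for all $f\in L^\times$. By antisymmetry, $\delta_g|_L$ is bounded for all $g\in\wt L^\times$. A second application of the assertion shows that $\delta_g$ is bounded on $\wt L$.
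\end{proof}

\subsection{Monomial valuations}
Let $\TT$ be an algebraic torus. A \defn{monomial} is a non-zero constant multiple of a character of $\TT$. A valuation on $\C(\TT)$ is \defn{monomial} if its value on each Laurent polynomial is the minimum of its values on the terms. We detect such valuations with the following observation.

\begin{lemma}\label{l:eigen}
Let $f_1,\dots,f_k$ be joint eigenvectors of a family of $v$-bounded $\C$-linear derivations, with pairwise distinct systems of complex eigenvalues. Then $v(\sum_jf_j)=\min_jv(f_j)$.
\end{lemma}

\begin{proof}
Each $f_j$ is obtained from the sum by applying a polynomial in the derivations with complex coefficients. Hence $v(f_j)\ge v(\sum_lf_l)$ for all $j$.
\end{proof}

\section{Framed local systems on a pair of pants}\label{s:pants}

We construct a log-canonical chart on a finite extension of $F_P$, and compute the Weyl group action at one boundary curve. The chart is a variant of those in \cite{FG,GS}. The calculus of $2$-forms is in the spirit of \cite{BeKo,Me}, and the formula for the Weyl group action comes from geometric crystals \cite{BK}. We include proofs because we need the Goldman bracket itself in all types.

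\subsection{A central extension}
Let $N=\dim U$, and let $(i_1,\dots,i_{2N})$ consist of two consecutive copies of a reduced word for the longest element $w_0\in W$. Let $L$ be the function field of the torus $\mathbb G_m^{2N}\times T\times T$, with generic point $(t_1,\dots,t_{2N},h_1,h_2)$. Set
\[
u=e_{i_1}(t_1)\cdots e_{i_N}(t_N),\qquad u'=e_{i_{N+1}}(t_{N+1})\cdots e_{i_{2N}}(t_{2N}).
\]

For $f,g\in\Ga(L)$, consider the $2$-form $(f|g)\coloneqq\langle f^{-1}df\wedge dg\,g^{-1}\rangle\in\Omega^2_{L/\C}$. Invariance of the Killing form makes this a group cocycle. It defines a central extension $\widehat G=\Ga(L)\times\Omega^2_{L/\C}$, with product
\[
(f,\eta)(g,\eta')=\big(fg,\ \eta+\eta'+(f|g)\big).
\]
Write $\hat g=(g,0)$. We have $(g|g^{-1})=0$, and the Lie algebra of $U$ is orthogonal to that of $B$. This gives the following rules, together with their analogues for $U^-$.
\begin{enumerate}
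\item[(R1)] The map $g\mapsto\hat g$ is a homomorphism on $U(L)$.
\item[(R2)] If $n\in\Ga(L)$ normalizes $T$ and $g\in U(L)$, then $\hat n\hat g\hat n^{-1}=\widehat{ngn^{-1}}$.
\item[(R3)] If $h\in T(L)$ is regular and $g\in U(L)$, then $\hat g\hat h$ is conjugate to $\hat h$.
\end{enumerate}
For (R3), write $gh=khk^{-1}$ with $k\in U(L)$, and apply (R1) and (R2).

Let $\Lambda\subseteq\Omega^2_{L/\C}$ be the $\C$-span of the forms $d\log m\wedge d\log m'$, where $m,m'$ are monomials. Call $h\in T(L)$ monomial if $\chi(h)$ is a monomial for every character $\chi$. Let $\Gamma\subseteq\widehat G$ consist of the pairs $(nh,\eta)$, where $n\in\Ga(\C)$ normalizes $T$, $h$ is monomial, and $\eta\in\Lambda$. The formula for the cocycle shows that $\Gamma$ is a subgroup.

\begin{lemma}\label{l:bruhat}
There are $a,b,a',b'\in U^-(L)$, and $\nu,\nu'\in\Gamma$ lying over $w_0$, such that $\hat u=\hat a\,\nu\,\hat b$ and $\hat u'=\hat a'\nu'\hat b'$.
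\end{lemma}

\begin{proof}
We have $e_i(t)=f_i(t^{-1})\,n_i(t)\,f_i(t^{-1})$. This identity also holds for the lifts to $\widehat G$, since the discrepancy is a $2$-form in the single variable $t$.

Suppose that an initial segment of $\hat u$ has the form $\hat a\nu\hat b$, with $\nu\in\Gamma$ lying over the corresponding initial segment $w$ of $w_0$. Let $e_i(t)$ be the next factor, so that $w\alpha_i>0$. Write $bf_i(t^{-1})=f_i(c)\,b_1$ with $b_1\in U^-\cap s_iU^-s_i$. Conjugation by $\nu$ takes $f_i(c)$ into $U^-$, and conjugation by $n_i(t)^{-1}$ takes $b_1$ into $U^-$. By (R1) and (R2), the next segment has the required form, with middle factor $\nu\,\widehat{n_i(t)}\in\Gamma$. The same induction applies to $u'$.
\end{proof}

\subsection{The chart}
A \defn{framed representation} of $\pi_1P$ consists of $x_1,x_2,x_3\in\Ga$ with $x_1x_2x_3=1$, together with Borel subgroups $B_j\ni x_j$. Here $x_j$ is the holonomy along $c_j$. Let $n,n'\in\Ga(L)$ be the images of $\nu,\nu'$, and define
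\[
x_1=uu'h_1,\qquad x_2=h_1^{-1}b'^{-1}h_1h_2\,a^{-1},\qquad x_3=(x_1x_2)^{-1},\qquad h_3=(n'h_1h_2n)^{-1}.
\]
Then $h_3$ is a monomial point of $T$. Since $u'b'^{-1}=a'n'$ and $a^{-1}=nbu^{-1}$, we have
\begin{equation}\label{e:x3}
x_1x_2=u\,\big(a'\cdot n'h_1h_2n\cdot b\big)\,u^{-1}.
\end{equation}
Thus $B_1=B$, $B_2=B^-$ and $B_3=uB^-$ give a framed representation. Each $x_j$ is conjugate to $h_j$, and each $h_j$ is a generic point of $T$.

The flag $uB^-$ lies in the open $U^-$-orbit, on which $U^-$ acts freely. Hence $x_2$ is the unique element of $U^-h_2$ for which $x_1x_2$ fixes $B_3$. It follows that the construction is equivariant for the free $T$-action that scales $t_l$ by $\alpha_{i_l}$ and fixes $h_1,h_2$. Put
\[
\TT\coloneqq(\mathbb G_m^{2N}\times T\times T)/T,\qquad \wt F_P\coloneqq\C(\TT).
\]

A point of $\TT$ is determined by the conjugacy class of its framed representation. Indeed, the pair $(B_1,B_2)$ leaves only the freedom of conjugating by $T$. The flag $B_3$ then determines $u$, the elements $x_1,x_2$ determine $u',h_1,h_2$, and the parameters in a factorization along a reduced word are unique.

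We have $\dim\TT=2N+r=\dim\Ga$, and a regular semisimple element lies in finitely many Borel subgroups. Forgetting the framing is therefore dominant and generically finite, so $\wt F_P$ is a finite extension of $F_P$. For strongly regular $x_j$, the element $h_j$ determines $B_j$. Hence
\begin{equation}\label{e:gen}
\wt F_P=F_P(h_1,h_2,h_3).
\end{equation}

\begin{proposition}\label{p:logcan}
The Goldman bivector on $\TT$ is translation invariant. A monomial is a Casimir if and only if some positive power of it is a constant multiple of $\chi_1(h_1)\chi_2(h_2)\chi_3(h_3)$, for some characters $\chi_j$ of $T$.
\end{proposition}

\begin{proof}
We use the standard description of the Goldman structure \cite{GHJW,AMM}. The general symplectic leaves are obtained by fixing the conjugacy classes of $x_1,x_2,x_3$. Up to a fixed non-zero constant, their symplectic form $\omega$ is the reduction of the fusion product of the three classes. Writing $x_j=g_jh_jg_j^{-1}$ with $h_j$ fixed, this means that
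\[
2\omega=(x_1|x_2)+\sum_{j=1}^3(g_jh_j\,|\,g_j^{-1}),
\qquad\text{or equivalently}\qquad
\prod_{j=1}^3\hat g_j\hat h_j\hat g_j^{-1}=(1,2\omega).
\]
Both equalities are understood on the fibres of $(h_1,h_2,h_3)$.

Consider the lifts
\[
X_1=\hat u\hat u'\hat h_1,\qquad X_2=\hat h_1^{-1}\hat b'^{-1}\hat h_1\hat h_2\hat a^{-1},\qquad X_3=(X_1X_2)^{-1}.
\]
By Lemma \ref{l:bruhat}, the computation \eqref{e:x3} is valid in $\widehat G$. It gives $X_1X_2=\hat u(\hat a'\cdot\nu'\hat h_1\hat h_2\nu\cdot\hat b)\hat u^{-1}$. By (R1)--(R3), each $X_j$ is then conjugate to an element of $\Gamma$ lying over $h_j$. In other words,
\[
X_j=\hat g_j\hat h_j\hat g_j^{-1}\cdot(1,\eta_j)
\]
for some $g_j\in\Ga(L)$ and $\eta_j\in\Lambda$. The relation $X_1X_2X_3=1$ yields $2\omega=-\eta_1-\eta_2-\eta_3$ on the fibres.

The $h_j$ are monomial, so the components of these fibres in $\TT$ are the cosets of a subtorus. We have shown that their symplectic forms are translates of a single invariant form. Both assertions follow.
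\end{proof}

\subsection{The Weyl group action}
For $x_1$ regular semisimple, exactly one Borel subgroup contains $x_1$ and is in relative position $s_i$ to $B_1$. Replacing $B_1$ with it is an involution on framed representations.

\begin{proposition}\label{p:weyl}
This involution defines an automorphism $\sigma_i$ of $\wt F_P$ over $F_P$, with $\sigma_i(h_1)=s_i\cdot h_1$. If $w$ is a monomial valuation on $\wt F_P$ with $w(\alpha_i(h_1))=0$, then $w(\sigma_im)=w(m)$ for every monomial $m$.
\end{proposition}

\begin{proof}
Put $\lambda=\alpha_i(h_1)$, and set
\[
p_l=\sum_{j\le l,\ i_j=i}t_j,\qquad c=\frac{\lambda-1}{p_{2N}},\qquad d_l=1+cp_l.
\]
In particular, $d_0=1$ and $d_{2N}=\lambda$. The element $f_i(y)$ commutes with $e_j(t)$ for $j\neq i$, while
\[
f_i(y)e_i(t)=e_i\Big(\frac t{1+yt}\Big)\,\alpha_i^\vee(1+yt)^{-1}f_i\Big(\frac y{1+yt}\Big).
\]
Induction on $l$ gives
\begin{equation}\label{e:push}
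f_i(c)\,e_{i_1}(t_1)\cdots e_{i_l}(t_l)=e_{i_1}(t_1')\cdots e_{i_l}(t_l')\,\alpha_i^\vee(d_l)^{-1}f_i(c/d_l),
\end{equation}
where $t'_l/t_l$ is a product of integer powers of $d_{l-1}$ and $d_l$.

Now conjugate the representation by $f_i(c)$. Taking $l=2N$ in \eqref{e:push}, and using $f_i(c/\lambda)h_1=h_1f_i(c)$, we find
\[
f_i(c)x_1f_i(-c)=e_{i_1}(t_1')\cdots e_{i_{2N}}(t'_{2N})\,(s_i\cdot h_1)\in B.
\]
Thus the new first flag is $f_i(-c)Bf_i(c)$, and the conjugation takes it to $B$. The conjugation preserves $B_2$ and $h_2$. By the case $l=N$, it takes $B_3$ to $e_{i_1}(t_1')\cdots e_{i_N}(t'_N)B^-$. The involution is therefore given by
\[
(t,h_1,h_2)\longmapsto(t',\,s_i\cdot h_1,\,h_2).
\]
It multiplies each monomial by a product of integer powers of the $d_l$. Finally,
\[
d_l=\frac{\lambda p_l+(p_{2N}-p_l)}{p_{2N}}.
\]
Divide the numerator and denominator by one of the $t_j$ with $i_j=i$. Both become sums of distinct characters of $\TT$, and corresponding terms differ by a factor of $1$ or $\lambda$. Hence $w(d_l)=0$.
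\end{proof}

\section{Extending the tautological torsor}\label{s:ext}

This section proves Main Theorem \ref{main1}. We show that a logarithmic valuation on $F_S$ is monomial on the chart of $P$. This determines its decomposition group in $W$, and allows us to represent $E_P$ by an integral cocycle.

\subsection{Twist flows and monomiality}

\begin{proposition}\label{p:mono}
Let $v$ be a logarithmic valuation on $F_S$. Every extension $w$ of $v|_{F_P}$ to $\wt F_P$ is monomial.
\end{proposition}

\begin{proof}
Extend $v$ to an algebraic closure of $F_S$, and embed $\wt F_P$ over $F_P$ in this closure so that the induced valuation is $w$. Let $\wt F_S$ be the compositum of $F_S$ and $\wt F_P$, and denote its valuation by $w$ as well. It is logarithmic by Lemma \ref{l:finite}.

The field $\wt F_S$ is the function field of a component of the variety of $\Ga$-local systems on $S$ with invariant flags along $c_1,c_2,c_3$. At a general point, these flags identify the centralizers of the three holonomies with $T$. Regluing $P$ to $Q$ by elements of these centralizers defines a rational action of $T^3$.

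The restrictions of a general local system to $P$ and to $Q$ are good, as one sees from the retraction in Subsection \ref{ss:sub}. They have no non-trivial automorphisms, so the action of $T^3$ is generically free. Each character $\theta=(\theta_1,\theta_2,\theta_3)$ of $T^3$ is therefore the weight of a non-zero semi-invariant $\tau_\theta\in\wt F_S$.

By Goldman's theorem on twist flows \cite{Go86}, the derivation $\delta_{\chi(h_j)}$ generates regluing along $c_j$ in the direction Killing-dual to $\chi$, up to a fixed non-zero constant. By antisymmetry,
\begin{equation}\label{e:twist}
\delta_{\tau_\theta}\big(\chi(h_j)\big)=\kappa_j\langle\chi,\theta_j\rangle\,\chi(h_j)
\end{equation}
for some $\kappa_j\in\C^\times$.

Let $M$ be the character lattice of $\TT$, and $M_0\subseteq M$ the sublattice of Casimirs. By Proposition \ref{p:logcan}, the bounded derivations $\delta_m$, $m\in M$, act diagonally on $\C[M]$. Two characters have the same eigenvalues exactly when they lie in the same coset of $M_0$. By Lemma \ref{l:eigen}, it suffices to prove that $w$ is monomial on $\C[M_0]$.

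Proposition \ref{p:logcan} and \eqref{e:twist} show that the bounded derivations $\delta_{\tau_\theta}$ act diagonally on $\C[M_0]$. They separate the elements of $M_0$, because the Killing form is non-degenerate. Lemma \ref{l:eigen} now completes the proof.
\end{proof}

\subsection{An integral cocycle}
A \defn{frame} over a field $K\supseteq F_P$ is a point of $E_P(K)$. It presents the generic holonomies $x_1,x_2,x_3$ as elements of $\Ga(K)$. For a valuation $w$ on $K$ and $t\in T(K)$, write $w(t)$ for the linear form $\chi\mapsto w(\chi(t))$ on the character lattice.

\begin{proposition}\label{p:extend}
Let $v$ be a logarithmic valuation on $F_S$ that is non-trivial on $F_P$. Then $E_P$ extends to the completed valuation ring of $v|_{F_P}$.
\end{proposition}

\begin{proof}
The field $F_1\coloneqq F_P(h_1)$ is Galois over $F_P$. Its Galois group embeds in $W$, and equals $W$ by Proposition \ref{p:weyl}. We may thus choose an extension $w$ of $v|_{F_P}$ to $\wt F_P$ for which $\mu\coloneqq w(h_1)$ is dominant. It is monomial by Proposition \ref{p:mono}. Let $K\subseteq K_1\subseteq\wt K$ be the completions of $F_P\subseteq F_1\subseteq\wt F_P$, with valuation rings $\OO\subseteq\OO_1\subseteq\wt\OO$. Put $I=\{i:\alpha_i(\mu)=0\}$.

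\smallskip
\emph{Step 1: the extension $\wt K/K$ is unramified.}
Consider a monomial valuation on $\C(T)$, given by a linear form $\mu'$. An element of its inertia group in $W$ fixes $\mu'$. It also fixes each character orthogonal to $\mu'$, since these characters have distinct residues. It is therefore trivial, and $\C(T)/\C(T)^W$ is unramified at this valuation. Apply this to $h_1,h_2,h_3$ and use \eqref{e:gen}.

\smallskip
\emph{Step 2: for $i\in I$, the automorphism $\sigma_i$ preserves $w$, and these $\sigma_i$ generate $D\coloneqq\operatorname{Gal}(K_1/K)$.}
The valuation $w\circ\sigma_i$ is another extension of $v|_{F_P}$, so it is monomial. By Proposition \ref{p:weyl}, it agrees with $w$ on monomials. Hence $w\circ\sigma_i=w$, and $s_i\in D$. Conversely, $D$ fixes $\mu$. Since $\mu$ is dominant, its stabilizer in $W$ is generated by the $s_i$ with $i\in I$.

\smallskip
\emph{Step 3: a distinguished frame.}
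In the notation of Section \ref{s:pants}, write $uu'h_1=gh_1g^{-1}$ with $g\in U$. Then $(1-\alpha_j(h_1))\psi_j(g)=\psi_j(uu')\ne0$ for all $j$. Conjugate by $g^{-1}$, and then by a uniquely determined element of $T$. We find that there is a unique frame $\epsilon_0$ in which
\[
x_1=h_1,\qquad B_2=kB^-\ \text{ with }k\in U\text{ and }\psi_1(k)=\dots=\psi_r(k)=1.
\]
By uniqueness, it is defined over $\wt F_P$.

Fix $i\in I$ and write $\sigma_i(\epsilon_0)=\epsilon_0\,n$. We claim that $n\in\Ga(\wt\OO)$. The automorphism $\sigma_i$ changes neither the local system nor $B_2$. In the frame $\sigma_i(\epsilon_0)$, we therefore have $x_1=s_i\cdot h_1$ and $B_2=\sigma_i(k)B^-$. Since $h_1$ is strongly regular, it follows that
\[
n=n_i(1)\,t\ \text{ for some }t\in T(\wt F_P),\qquad n\,\sigma_i(k)B^-=kB^-.
\]

Let $P_i\supseteq B$ be the minimal parabolic subgroup attached to $\alpha_i$. The open set $P_iB^-/B^-$ projects $P_i$-equivariantly onto the flag variety $\mathbb P^1$ of the Levi quotient. In a suitable coordinate $z$, this projection sends $k'B^-$ to $\psi_i(k')$ for $k'\in U$, and $n$ acts by $z\mapsto-1/(\alpha_i(t)z)$. As $\psi_i(k)=\psi_i(\sigma_i(k))=1$, we get $\alpha_i(t)=-1$. In particular, $s_i$ fixes $w(t)$.

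On the other hand, $\sigma_i^2=1$ gives $n\,\sigma_i(n)=1$. Since $\sigma_i$ preserves $w$, this implies $s_i\cdot w(t)+w(t)=0$. Hence $w(t)=0$, proving the claim.

\smallskip
\emph{Step 4: descent.}
The frames in which $x_1=h_1$ form a $T$-torsor over $K_1$. It has a $K_1$-point $\epsilon$ by Hilbert's Theorem 90. Write $\epsilon=\epsilon_0\,t_0$ with $t_0\in T(\wt K)$. By Step 1, we may modify $\epsilon$ by an element of $T(K_1)$ so that $t_0\in T(\wt\OO)$.

The cocycle $\sigma\mapsto\epsilon^{-1}\sigma(\epsilon)$ on $D$ represents $E_P$ over $K$. By Step 3, its value $t_0^{-1}n\,\sigma_i(t_0)$ at $\sigma_i$ is integral for $i\in I$. By Step 2, all its values lie in $\Ga(\OO_1)$. Since $\OO_1/\OO$ is an \'etale Galois extension with group $D$, the cocycle defines a $\Ga$-torsor over $\OO$.
\end{proof}

\subsection{Proof of Main Theorem \ref{main1}}
Let $v$ be a regular valuation on $F$. Suppose that $v$ is trivial on $F_{\Sigma'}$, where $\Sigma'$ is $H$ or $P$. Then $F_{\Sigma'}\subseteq\OO_v$, and the base change of $E_{\Sigma'}$ to $\OO_v$ extends $E$.

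We may therefore assume that $v$ is non-trivial on both fields. Choose $h\in F_H^\times$ with $v(h)\neq0$. By \eqref{e:commute} and Lemma \ref{l:dich}, $v|_{F_S}$ is logarithmic. Proposition \ref{p:extend} provides an extension of $E_P$, whose base change is the required extension of $E$. \qed

\section{Non-existence of Poisson models}\label{s:non}

We now detect the ramification of $E$ by a cohomological invariant, and deduce Main Theorem \ref{main2}. We omit Tate twists, since all fields contain $\C$.

\subsection{Unramified cohomology}
Let $A$ be a finite abelian group or $\mathbb Q/\Z$, and let $d\ge1$. For a smooth irreducible variety $Y$, let $H^d_{\rm nr}(Y)\subseteq H^d(\C(Y),A)$ consist of the classes with zero residue along every prime divisor of $Y$. We use the following consequences of Bloch--Ogus theory; see \cite[Sections 3 and 4]{CT}.
\begin{enumerate}
\item[(U1)] The group $H^d_{\rm nr}(Y)$ consists of the global sections of the Zariski sheaf associated with \'etale cohomology. A class in it can thus be evaluated at any field-valued point of $Y$.
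\item[(U2)] If $Y$ is proper, this subgroup depends only on $\C(Y)$. By (U1) and the valuative criterion, the value of such a class at a $K$-point has zero residue at every discrete valuation of $K/\C$.
\item[(U3)] We have $H^d_{\rm nr}(\mathbb A^n)=0$.
\end{enumerate}

A \defn{cohomological invariant} of $\Ga$ is a family of maps $\iota:H^1(K,\Ga)\to H^d(K,A)$, natural in the field $K\supseteq\C$. Rost's compatibility theorem gives the following; see \cite[Part I, Sections 11--12 and Appendix C]{GMS}.
\begin{enumerate}
\item[(U4)] If a torsor extends to a completed discrete valuation ring, then its invariant has zero residue. For a torsor over a smooth irreducible variety $Y$, the invariant of the generic fibre lies in $H^d_{\rm nr}(Y)$, and its value at any point is the invariant of the fibre there.
\end{enumerate}

\begin{lemma}\label{l:inv}
There are a cohomological invariant $\iota$ of $\Ga$, a field $K\supseteq\C$, and a $\Ga$-torsor $E'$ over $K$, such that $\iota(E')$ has a non-zero residue at some discrete valuation of $K/\C$.
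\end{lemma}

\begin{proof}
Suppose first that the centre $Z$ of $\Gs$ contains an element $z\neq1$. Let $\iota:H^1(K,\Ga)\to H^2(K,Z)$ be the connecting map. Choose a lift $b\in\Gs$ of a Coxeter element. Taking the commutator with $b$ is an isogeny of the maximal torus of $\Gs$. Hence $b$ has finite order, and there is an element $a$ of finite order with $[a,b]=z$. Choose $m$ with $a^m=b^m=1$.

The images of $a$ and $b$ define a homomorphism $(\Z/m)^2\to\Ga$. Over $K=\C(y_1,y_2)$, let $E'$ be induced from the torsor of $m$-th roots of $y_1$ and $y_2$. Using the lifts $a^ib^j$, we see that $\iota(E')$ is the image of $\pm(y_1)\cup(y_2)$ under the map $\Z/m\to Z$, $1\mapsto z$. Its residue at $y_1=0$ is non-zero.

If $Z=1$, then $G$ has type $G_2$, $F_4$ or $E_8$. Let $\iota$ be the Rost invariant \cite[Part II]{GMS}. The standard inclusions $G_2\subset F_4\subset E_8$ have Dynkin index one, and so preserve this invariant. Over $K=\C(y_1,y_2,y_3)$, let $E'$ be induced from the octonion algebra with parameters $y_1,y_2,y_3$. Then $\iota(E')$ is the mod $2$ symbol $(y_1)\cup(y_2)\cup(y_3)$. Its residue at $y_1=0$ is again non-zero.
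\end{proof}

\subsection{Proof of Main Theorem \ref{main2}}
The first assertion is the case of the second in which $X'$ is a point. We may replace $X'$ with its smooth locus. Choose $\iota$, $K$ and $E'$ as in Lemma \ref{l:inv}, and let
\[
\xi\in H^d_{\rm nr}(X^\circ\times X')
\]
be the invariant of the pullback of $E$. By Lemma \ref{l:versal} and (U4), the class $\xi$ takes the value $\iota(E')$ at some $K$-point $x$ of $X^\circ\times X'$. In particular, $\xi\ne0$.

Let $Y$ be a smooth Poisson variety that is Poisson birational to $X\times X'$. The local ring of any prime divisor of $Y$ is closed under the bracket. The corresponding valuation therefore restricts to a valuation on $F$ that is either trivial, or discrete and regular. By Main Theorem \ref{main1}, the pullback of $E$ extends to the completion of this local ring. It follows from (U4) that
\[
0\neq\xi\in H^d_{\rm nr}(Y).
\]
By (U3), $Y$ is not an affine space.

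Suppose finally that $Y$ is proper. By (U2), $\xi$ is then unramified on a smooth compactification of $X^\circ\times X'$. Its value $\iota(E')$ at $x$ thus has zero residue at every discrete valuation of $K/\C$. This contradicts Lemma \ref{l:inv}. \qed

\smallskip
Corollary \ref{cor} restates the assertion about affine space. Log-canonical and Darboux brackets are polynomial, of degree two and zero, respectively.

\end{document}
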